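\documentclass[english]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hyphens]{url}
\usepackage{hyperref}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\su}{\subseteq}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Beating Behrend-type constructions in the\\ Ruzsa--Szemer\'edi problem for simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}\noindent
We study the maximum number $f_k(n)$ of edges in a $(k-1)$-uniform hypergraph on $n$ vertices in which every edge lies in exactly one simplex. The statement $f_k(n)=o(n^{k-1})$ implies Szemer\'edi's theorem for $k$-term progressions, and the lower bounds in the literature come from Behrend-type constructions, with density of the form $\exp(-(\log n)^{c_k})$. We show that this is the wrong order of magnitude for every $k\ge 4$. More specifically, we prove $f_4(n)\ge n^3/(\log n)^{O(\log\log n)}$, and $f_k(n)\ge n^{k-1}/(\log\log n)^{O(1)}$ for $k\ge 5$. In particular, the tetrahedron removal lemma does not hold with quasipolynomial bounds, and the removal lemma for any larger simplex requires at least doubly exponential bounds.

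Our construction relies on a building block, made from the idempotents modulo a product of many primes, which allows us to use Behrend's sum of squares without losing a constant factor for each carry.
\end{abstract}

\section{Introduction}

Let $r_k(N)$ be the maximum size of a subset of $\{1,\dots,N\}$ without a $k$-term arithmetic progression. Improving on Salem and Spencer \cite{salem-spencer}, Behrend \cite{behrend} showed in 1946 that $r_3(N)\ge N\exp(-C(\log N)^{1/2})$, and in 1961 Rankin \cite{rankin} extended this to $r_k(N)\ge N\exp(-C_k(\log N)^{1/\lceil\log_2k\rceil})$. In these constructions one writes integers in a large base and prescribes the sum of the squares of the digits. In order to control the carries, one gives up a constant factor in the density for every digit. Elsholtz, Proske and Sauermann \cite{eps} discovered, in the setting of $\mathbb{F}_p^n$, that the classical factor $1/2$ per digit can be improved. This led to a better constant $C$ in Behrend's bound, due to Elsholtz, Hunter, Proske and Sauermann \cite{ehps}, and to a further improvement by Elsholtz and Roth \cite{elsholtz-roth}. The shape of these bounds cannot be changed: upper bounds of the form $N\exp(-(\log N)^{c_k})$ were proved by Kelley and Meka \cite{kelley-meka} for $k=3$, and in the recent preprint \cite{openai} for all $k$.

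The same constructions are the source of the lower bounds for the extremal problem that lies behind the combinatorial proofs of Szemer\'edi's theorem. A \emph{simplex} in a $(k-1)$-uniform hypergraph is a set of $k$ vertices all of whose $(k-1)$-element subsets are edges. So a simplex is a triangle for $k=3$ and a tetrahedron for $k=4$. Let $f_k(n)$ be the maximum number of edges of a $(k-1)$-uniform hypergraph on $n$ vertices in which every edge lies in exactly one simplex. Ruzsa and Szemer\'edi \cite{ruzsa-szemeredi} proved $f_3(n)=o(n^2)$, and Frankl and R\"odl \cite{frankl-rodl} proved $f_4(n)=o(n^3)$. The bound $f_k(n)=o(n^{k-1})$ for all $k$ follows from the hypergraph removal lemma of Gowers \cite{gowers} and of Nagle, R\"odl, Schacht and Skokan \cite{nagle-rodl-schacht,rodl-skokan}. It implies Szemer\'edi's theorem because of the well-known inequality
\begin{equation}\label{eq-classical}
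\frac{f_k(n)}{n^{k-1}}\ge c_k\cdot\frac{r_k(n)}{n},
\end{equation}
and it also implies the multidimensional Szemer\'edi theorem (see \cite{gowers,solymosi}).

Read in the other direction, (\ref{eq-classical}) turns the constructions of Behrend and Rankin into lower bounds for $f_k(n)$. Using corner-free sets instead of progression-free sets, the constant factors in the exponents of these bounds were improved by Linial and Shraibman \cite{linial-shraibman} and Green \cite{green} for $k=3$, and by Hambardzumyan, Pitassi, Sherif, Shirley and Shraibman \cite{hpsss} for $k\ge 4$. As far as we know, every lower bound for $f_k(n)/n^{k-1}$ in the literature is at most $\exp(-(\log n)^{c_k})$ for some $c_k>0$. The upper bounds come from regularity methods and tend to zero extremely slowly (see the survey \cite{conlon-fox}). Since the Behrend-type shape has turned out to be the truth for progressions, it is natural to ask whether it is also the truth for $f_k(n)$. In this paper, we show that the answer is negative already for tetrahedra.

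\begin{theorem}\label{thm-four}
There is a constant $C$ such that for every sufficiently large $n$, there is a $3$-uniform hypergraph on $n$ vertices with at least
\[\frac{n^3}{(\log n)^{C\log\log n}}\]
edges in which every edge lies in exactly one tetrahedron.
\end{theorem}

For larger simplices we obtain much denser hypergraphs.

\begin{theorem}\label{thm-five}
There is an absolute constant $C$ such that for every $k\ge 5$ and every $n$ that is sufficiently large in terms of $k$, we have
\[f_k(n)\ge \frac{n^{k-1}}{(\log\log n)^{C}}.\]
\end{theorem}

These theorems give lower bounds for the simplex removal lemma. Let $\delta_k(\eps)$ be the supremum of all $\delta$ such that, for all $n$, every $(k-1)$-uniform hypergraph on $n$ vertices with at most $\delta n^k$ simplices can be made simplex-free by deleting at most $\eps n^{k-1}$ edges. The removal lemma states that $\delta_k(\eps)>0$. The lower bounds for $1/\delta_k(\eps)$ that follow from Behrend-type constructions are quasipolynomial in $1/\eps$.

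\begin{corollary}\label{coro-removal}
There is an absolute constant $c>0$ such that, whenever $\eps>0$ is sufficiently small in terms of $k$,
\[\frac{1}{\delta_4(\eps)}\ge \exp\Big(\exp\big(c\sqrt{\log(1/\eps)}\big)\Big)\qquad\text{and}\qquad \frac{1}{\delta_k(\eps)}\ge \exp\big(\exp(\eps^{-c})\big)\quad\text{for }k\ge 5.\]
\end{corollary}

Our results do not give new lower bounds for $r_k(N)$, and they leave the case $k=3$ open. What they show about progressions is that (\ref{eq-classical}) is very far from being tight. For $k\ge 5$, no upper bound for $f_k(n)$ can give more than $r_k(N)\le N/(\log\log N)^{O(1)}$ by means of (\ref{eq-classical}). So this route to Szemer\'edi's theorem cannot reach the bound $N\exp(-(\log\log N)^{c_k})$ of Leng, Sah and Sawhney \cite{leng-sah-sawhney}, and already for $k=4$ it cannot reach the bound in \cite{openai}.

Our starting point is the same as in \cite{eps,ehps}: we look for a building block that handles the carries in Behrend's construction more efficiently. In the hypergraph problem, one is free to attach additional data to the vertices. We use this freedom to distribute the carries among the $k$ vertices of each simplex, in such a way that any $k-1$ of the vertices see essentially unconstrained data. The difficulty is to enforce that the distributed data really describe small integers. Our building block enforces this for all carries simultaneously, with a bounded number of congruences. These are shorter than the congruences we started with, and so they can be treated recursively.

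Several ingredients have been used before. The tests in Definition \ref{defi-test} are protocols in the number-on-the-forehead model of Chandra, Furst and Lipton \cite{cfl}, whose connection with $f_k(n)$ was developed in \cite{alon-shraibman,lps}. Keeping track of the carries in Behrend's construction, instead of forbidding them, is an idea from \cite{lps,linial-shraibman} (where it still costs a constant factor per digit). Splitting auxiliary values and their products into random summands is a standard technique in secure multiparty computation, see for example \cite{beaver,bbcgi}, and the observation behind Lemma \ref{lemma-key} is related to the lifting of shares in \cite{bks}. Finally, detecting a large gap in an inner product with only bounded precision, as we do for $k=5$, is in the spirit of the construction of graphs with large induced matchings by Fischer et al.\ \cite{fischer-et-al}.

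In Section \ref{sect-overview} we deduce our results from one key proposition. The building blocks are constructed in Section \ref{sect-blocks}, and they are used in Section \ref{sect-shortening} to prove that proposition. Section \ref{sect-concluding} contains some remarks and open problems.

\section{Proof Overview}
\label{sect-overview}

Let $k\ge 3$. By a \emph{box} we mean a product $X=X_1\times\dots\times X_k$ of non-empty finite sets of the same size, and we call this size the \emph{side} of $X$. The product $X\times W$ of two boxes is again regarded as a box, with the $k$ factors $X_i\times W_i$. So the $i$-th coordinate of a point $(x,w)\in X\times W$ is the pair $(x_i,w_i)$. The sets $X_i$ will be the vertex classes of our hypergraph, and the following two definitions describe what we need from its set of simplices.

\begin{definition}
A subset $R$ of a box of side $n$ is called \emph{separated} if any two distinct points of $R$ differ in at least two coordinates. The \emph{density} of a separated set $R$ is $|R|/n^{k-1}$ (which is at most $1$).
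\end{definition}

\begin{definition}\label{defi-test}
Let $X$ be a box and $R\su\Omega\su X$. A \emph{test for $R$ inside $\Omega$} consists of maps $\tau_i:X\to Y_i$ to finite sets for $i=1,\dots,k$, such that $\tau_i$ does not depend on the $i$-th coordinate and the following holds: whenever $x\in R$ and $x'\in\Omega$ satisfy $\tau_i(x)=\tau_i(x')$ for all $i$, we have $x'\in R$. The \emph{cost} of the test is $\sum_i\log_2|Y_i|$. If $\Omega=X$, we simply speak of a \emph{test for $R$}.
\end{definition}

The following proposition is standard (compare \cite{alon-shraibman,lps}), and we include its short proof at the end of this section.

\begin{proposition}\label{prop-hypergraph}
Suppose that in a box of side $n$ with $k$ factors, there is a separated set of density at least $\delta$ which has a test of cost at most $\Gamma$. Then $f_{k'}(k'n)\ge 2^{-\Gamma}\delta\, n^{k'-1}$ for all $k'\ge k$.
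\end{proposition}

Constructions of corner-free sets can be viewed as tests for the separated set $\{x\in\Z_N^k\mid x_1+\dots+x_k=0\}$. Instead of testing this set itself, we will test a lift of it, in the following sense.

\begin{definition}
Let $X$ and $W$ be boxes, let $R\su X$, and let $\delta>0$. A set $R^*\su X\times W$ is called a \emph{$\delta$-lift} of $R$ if the fibre $\{w\in W\mid (x,w)\in R^*\}$ is empty for every $x\notin R$, and is separated with density at least $\delta$ for every $x\in R$.
\end{definition}

\begin{fact}\label{fact-compose}
The following statements hold:
\begin{itemize}
\item[(i)] A $\delta$-lift of a separated set of density $\delta'$ is separated and has density at least $\delta\delta'$.
\item[(ii)] A $\delta$-lift of a $\delta'$-lift of $R$ is a $\delta\delta'$-lift of $R$.
\item[(iii)] Let $R\su\Omega\su\Omega'$. If $\Omega$ has a test inside $\Omega'$ of cost $\Gamma$, and $R$ has a test inside $\Omega$ of cost $\Gamma'$, then $R$ has a test inside $\Omega'$ of cost $\Gamma+\Gamma'$.
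\end{itemize}
\end{fact}
\begin{proof}
For (i), suppose that two points $(x,w)$ and $(x',w')$ of the lift agree outside the $i$-th coordinate. Then $x=x'$ since the original set is separated, and hence $w=w'$ since the fibre over $x$ is separated. The density bound follows by summing over the fibres. Statement (ii) follows by applying (i) to the fibre over each $x\in R$. For (iii), use both tests at once. If $x\in R$ and $x'\in\Omega'$ have the same values, then the first test shows $x'\in\Omega$, and therefore the second test shows $x'\in R$.
\end{proof}

For our recursion we need a class of equations that is somewhat larger than the class of linear ones. Throughout the paper, we fix $K=20000$.

\begin{definition}
A \emph{star congruence} on a box $X$ is a condition of the form
\begin{equation}\label{eq-star}
\sum_{j=1}^k g_j(x_h,x_j)\equiv 0\pmod m,
\end{equation}
where $m$ is a positive integer, $h\in\{1,\dots,k\}$ is an index (called the \emph{centre}), and $g_1,\dots,g_k$ are arbitrary integer-valued functions. For a positive integer $\ell$, a \emph{star system of length $\ell$} is a list of at most $K$ star congruences, with possibly different centres and moduli, such that all moduli are less than $2^\ell$.
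\end{definition}

Note that every congruence whose terms each depend on a single coordinate is a star congruence. The following proposition is the heart of this paper. It says that, after passing to a lift, every star system can be traded for a shorter one at a small cost.

\begin{proposition}\label{prop-shortening}
There are absolute constants $C_0\ge1$ and $\ell_0\ge 8$ such that the following holds. Let $k\in\{4,5\}$, let $\ell\ge\ell_0$ be an integer, and define
\[(\ell',\Delta)=\begin{cases}
(\lfloor \ell/2\rfloor,\ C_0\log_2\ell) &\text{if }k=4,\\
(\lfloor \ell^{2/3}\rfloor,\ C_0) &\text{if }k=5.
\end{cases}\]
Then there is a box $W$ of side at most $2^{\ell/4}$, depending only on $k$ and $\ell$, with the following property. Whenever $R\su X$ is the solution set of a star system of length $\ell$ on a box $X$, there are sets $R^*\su R'\su X\times W$ such that
\begin{itemize}
\item[(i)] $R^*$ is a $2^{-C_0}$-lift of $R$,
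\item[(ii)] $R'$ is the solution set of a star system of length $\ell'$ on $X\times W$, and
\item[(iii)] $R^*$ has a test inside $R'$ of cost at most $\Delta$.
\end{itemize}
\end{proposition}

We prove Proposition \ref{prop-shortening} in Section \ref{sect-shortening}. Roughly speaking, we write the given congruences in base $2^b$, so that there are $t=O(\ell/b)$ carries. Once the carries are available, all of the congruences can be replaced by a single sum of squares with $O(b+\log\ell)$ binary digits. The building block that provides the carries is defined by a star system of length $O(t\log t)$, and this is less than $\ell/2$ as soon as $b$ is a large multiple of $\log\ell$.

In order to iterate the proposition, define $\Gamma_k(\ell)=5K\ell_0$ for $\ell<\ell_0$, and $\Gamma_k(\ell)=\Gamma_k(\ell')+\Delta$ for $\ell\ge\ell_0$, with $\ell'$ and $\Delta$ as above. This recursion takes at most $\log_2\ell$ steps for $k=4$, and $O(\log\log\ell)$ steps for $k=5$. Hence, as $\ell\to\infty$,
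\begin{equation}\label{eq-Gamma}
\Gamma_4(\ell)=O\big((\log\ell)^2\big)\qquad\text{and}\qquad\Gamma_5(\ell)=O(\log\log\ell).
\end{equation}

\begin{corollary}\label{coro-iteration}
For $k\in\{4,5\}$ and every positive integer $\ell$, there is a box $V$ of side at most $2^{\ell/2}$ with the following property. Whenever $R\su X$ is the solution set of a star system of length $\ell$ on a box $X$, there is a $2^{-\Gamma_k(\ell)}$-lift of $R$ in $X\times V$ which has a test of cost at most $\Gamma_k(\ell)$.
\end{corollary}

\begin{proof}[Proof, assuming Proposition \ref{prop-shortening}]
We use induction on $\ell$. If $\ell<\ell_0$, let $V$ have side $1$, so that $R\times V$ is a $1$-lift of $R$. Every term in (\ref{eq-star}) depends on at most two coordinates, so the left-hand side can be written as $G_1+\dots+G_k$, where $G_i$ does not depend on $x_i$. Let $\tau_i$ list the residues $G_i\bmod m$ for all congruences of the system. This is a test of cost at most $kK\ell\le\Gamma_k(\ell)$.

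Now let $\ell\ge\ell_0$, and take $W$, $R^*$ and $R'$ as in Proposition \ref{prop-shortening}. Note that $1\le\ell'\le\ell/2$. Let $V'$ be the box given by the induction hypothesis for $\ell'$, and let $R''\su X\times W\times V'$ be a $2^{-\Gamma_k(\ell')}$-lift of $R'$ with a test of cost at most $\Gamma_k(\ell')$. The box $V=W\times V'$ has side at most $2^{\ell/4+\ell'/2}\le 2^{\ell/2}$. Define
\[R^{**}=\{(x,w,v)\in R''\mid (x,w)\in R^*\}.\]
Since $R^*\su R'$, this set is a $2^{-\Gamma_k(\ell')}$-lift of $R^*$. By Fact \ref{fact-compose}(ii) and $C_0\le\Delta$, it is a $2^{-\Gamma_k(\ell)}$-lift of $R$. Since $R''\su R'\times V'$, the test for $R^*$ inside $R'$ is also a test for $R^{**}$ inside $R''$ (ignoring $v$). So by Fact \ref{fact-compose}(iii), the set $R^{**}$ has a test of cost at most $\Gamma_k(\ell')+\Delta=\Gamma_k(\ell)$.
\end{proof}

We can now deduce the results stated in the introduction.

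\begin{proof}[Proof of Theorems \ref{thm-four} and \ref{thm-five}, assuming Propositions \ref{prop-hypergraph} and \ref{prop-shortening}]
Fix $k'\ge 4$, let $k=\min\{k',5\}$, and let $n$ be large. Let $\ell=\lceil\log_2n\rceil$, and let $\omega\le\sqrt{2n}$ be the side of the box $V$ in Corollary \ref{coro-iteration}. Put $N=\lfloor n/(k'\omega)\rfloor$, so that $N<2^\ell$ and $n/2\le k'N\omega\le n$. The set
\[R=\{x\in\Z_N^k\mid x_1+\dots+x_k=0\}\]
is separated, has density $1$, and is the solution set of a star system of length $\ell$. By Corollary \ref{coro-iteration} and Fact \ref{fact-compose}(i), a box of side $N\omega$ contains a separated set of density at least $2^{-\Gamma_k(\ell)}$ with a test of cost at most $\Gamma_k(\ell)$. As $f_{k'}$ is non-decreasing, Proposition \ref{prop-hypergraph} gives
\[f_{k'}(n)\ge 4^{-\Gamma_k(\ell)}\cdot\Big(\frac{n}{2k'}\Big)^{k'-1}.\]
By (\ref{eq-Gamma}) we have $4^{\Gamma_4(\ell)}\le(\log n)^{O(\log\log n)}$ and $4^{\Gamma_5(\ell)}\le(\log\log n)^{O(1)}$, with absolute implied constants. Both theorems follow, since $(2k')^{k'-1}\le\log\log n$ for large $n$.
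\end{proof}

\begin{proof}[Proof of Corollary \ref{coro-removal}]
Suppose that $f_k(n)>k\eps n^{k-1}$. An extremal hypergraph for $f_k(n)$ has exactly $f_k(n)/k<n^{k}/n$ simplices. They are edge-disjoint and there are more than $\eps n^{k-1}$ of them, so $\delta_k(\eps)\le 1/n$. Let $c>0$ be a sufficiently small absolute constant, and let $\eps$ be small. By Theorems \ref{thm-four} and \ref{thm-five}, the inequality $f_k(n)>k\eps n^{k-1}$ holds for $n=\lceil\exp(\exp(c\sqrt{\log(1/\eps)}))\rceil$ if $k=4$, and for $n=\lceil\exp(\exp(\eps^{-c}))\rceil$ if $k\ge5$.
\end{proof}

It remains to give the postponed proof of Proposition \ref{prop-hypergraph}.

\begin{proof}[Proof of Proposition \ref{prop-hypergraph}]
Let $R\su X$ be the given set and $\tau_1,\dots,\tau_k$ its test. We first show that the assumption for $k$ implies the assumption for $k+1$. Identify $X_k$ with $\Z_n$, and consider the set of all $(x_1,\dots,x_{k-1},y,z)$ with $(x_1,\dots,x_{k-1},y+z)\in R$. This set is separated and has the same density as $R$. It has a test of the same cost, given by the maps $\tau_i(x_1,\dots,x_{k-1},y+z)$ for $i=1,\dots,k$ together with a constant map. So we may assume that $k'=k$.

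By the pigeonhole principle, there is a subset $R_0\su R$ of size at least $2^{-\Gamma}\delta n^{k-1}$, consisting of all points of $R$ on which $(\tau_1,\dots,\tau_k)$ takes a certain value. Define a hypergraph on the disjoint union of $X_1,\dots,X_k$ by viewing each point of $R_0$ as a set of $k$ vertices, and taking all of its $(k-1)$-element subsets as edges. Any two vertices of a simplex lie in a common edge, so every simplex has one vertex in each class and is therefore a point $x\in X$. For every $i$, this point agrees with some point of $R_0$ outside the $i$-th coordinate, so $\tau_i(x)$ equals the value of $\tau_i$ on $R_0$. Hence $x\in R$, and therefore $x\in R_0$. Thus, the simplices are precisely the points of $R_0$. Since $R_0$ is separated, every edge lies in exactly one simplex, and the number of edges is $k|R_0|$.
\end{proof}

\section{Construction of the building blocks}
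\label{sect-blocks}

Throughout this section, we fix $k\in\{4,5\}$. We begin with a notion of degree, which tells us which conditions can be tested cheaply.

\begin{definition}
Let $\Omega$ be a subset of a box and let $S\su\{1,\dots,k\}$. A function $F:\Omega\to\Z$ is called \emph{$S$-local on $\Omega$} if, for every $i\notin S$, we have $F(x)=F(x')$ whenever $x,x'\in\Omega$ agree outside the $i$-th coordinate. A function has \emph{degree at most $d$ on $\Omega$} if it is a sum of functions each of which is $S$-local on $\Omega$ for some $S$ with $|S|\le d$.
\end{definition}

Every function of the coordinates in $S$ is $S$-local, but if $\Omega$ is a proper subset of the box there can be many other $S$-local functions. We will use the following immediate observations without further comment. An $S$-local function is also $S'$-local for every $S'\supseteq S$. Any function of an $S$-local function and an $S'$-local function is $(S\cup S')$-local. Finally, an $S$-local function on $\Omega$ remains $S$-local on every subset of $\Omega\times W$, for every box $W$.

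\begin{fact}\label{fact-gap}
Let $F$ be a function of degree at most $k-1$ on a subset $\Omega$ of a box $X$. Suppose that all values of $F$ lie in $\{0\}\cup[\lambda,L\lambda]$, where $\lambda>0$ and $L$ is a positive integer. Then $\{x\in\Omega\mid F(x)=0\}$ has a test inside $\Omega$ of cost at most $k\log_2(2kL)$.
\end{fact}
\begin{proof}
If $i\notin S$, then an $S$-local function is constant on the intersection of $\Omega$ with each line in direction $i$, so it extends to a function on $X$ not depending on the $i$-th coordinate. Hence on $\Omega$ we can write $F=G_1+\dots+G_k$, where $G_i:X\to\Z$ does not depend on the $i$-th coordinate. For $x\in\Omega$, the integer $\sum_i\lfloor kG_i(x)/\lambda\rfloor$ lies in the interval $(kF(x)/\lambda-k,\,kF(x)/\lambda]$. So it lies in $\{-k+1,\dots,0\}$ if $F(x)=0$, and in $\{1,\dots,kL\}$ otherwise. These two sets are disjoint modulo $2kL$, and so we can take $\tau_i$ to be the residue of $\lfloor kG_i/\lambda\rfloor$ modulo $2kL$.
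\end{proof}

Let us now define the building blocks. For a positive integer $t$, let $p_1<\dots<p_t$ be the first $t$ primes larger than $1000t$, and let $P_t=p_1\dotsm p_t$. Since the $j$-th prime is at most $j^2$ for $j\ge2$, we have $p_t\le(1001t)^2$ and therefore
\begin{equation}\label{eq-size-P}
\log_2P_t\le 2t\log_2(1001t).
\end{equation}

\begin{definition}\label{defi-block}
Let $U_t$ be the box all of whose factors are $\Z_{P_t}^{k+1}$. For $w=(w_1,\dots,w_k)\in U_t$, write $w_i=(w_{i,0},\dots,w_{i,k})$, and let $s_h(w)=w_{1,h}+\dots+w_{k,h}$ for $h=0,\dots,k$. Let $A_t\su U_t$ be the solution set of the congruences
\begin{equation}\label{eq-block}
s_h(w)\equiv w_{h,0}\cdot s_0(w)\quad\text{for }h=1,\dots,k,\qquad\text{and}\qquad s_1(w)+\dots+s_k(w)\equiv s_0(w)
\end{equation}
modulo $P_t$. The \emph{building block} $B_t$ is the set of all $w\in A_t$ such that $w_{1,0},\dots,w_{k,0}$ are coprime to $P_t$.
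\end{definition}

Note that (\ref{eq-block}) consists of $k+1$ star congruences. Indeed, the $h$-th of them reads $\sum_j(w_{j,h}-w_{h,0}w_{j,0})\equiv0$, and the last one is linear. Also note that $B_t$ has a test inside $A_t$ of cost $k$, in which $\tau_{i+1}$ records whether $w_{i,0}$ is coprime to $P_t$ (with indices modulo $k$).

For $w\in A_t$, summing the first $k$ congruences and using the last one gives $s_0(w)^2\equiv s_0(w)\pmod{P_t}$. So for each $a=1,\dots,t$, there is a unique $c_a(w)\in\{0,1\}$ with $s_0(w)\equiv c_a(w)\pmod{p_a}$. We call
\[c(w)=(c_1(w),\dots,c_t(w))\in\{0,1\}^t\]
the \emph{word} of $w$. The next fact shows that any word can be stored in $B_t$ at the price of a factor of at most $2$ in the density, no matter how large $t$ is.

\begin{fact}\label{fact-words}
For every $\gamma\in\{0,1\}^t$, the set $\{w\in B_t\mid c(w)=\gamma\}$ is separated and has density at least $1/2$.
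\end{fact}
\begin{proof}
Let $e\in\Z_{P_t}$ be the residue with $e\equiv\gamma_a\pmod{p_a}$ for all $a$, and note that $e^2=e$. A point $w\in U_t$ lies in $A_t$ and has word $\gamma$ if and only if
\[s_0(w)=e\qquad\text{and}\qquad s_h(w)=w_{h,0}\cdot e\quad\text{for }h=1,\dots,k.\]
Fix $i$, and choose $w_j$ arbitrarily for all $j\ne i$. Then there is exactly one $w_i$ satisfying these equations: the first equation determines $w_{i,0}$, and the others then determine $w_{i,1},\dots,w_{i,k}$. So the solutions form a separated set of density $1$, and for a uniformly random solution each $w_{i,0}$ is uniformly distributed in $\Z_{P_t}$. The probability that some $w_{i,0}$ is divisible by some $p_a$ is therefore at most $kt/(1000t)<1/2$.
\end{proof}

The following lemma is the reason why the stored word is useful. Although its entries are defined modulo $t$ different primes, they behave like linear functions over the integers.

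\begin{lemma}\label{lemma-key}
For every $a=1,\dots,t$, the function $c_a$ has degree at most $1$ on $B_t$.
\end{lemma}
\begin{proof}
For $w\in B_t$, let $u_i\in\{1,\dots,p_a-1\}$ be the residue of $w_{i,0}$ modulo $p_a$. Then $u_i$ only depends on $w_i$, and
\[c_a(w)=u_1+\dots+u_k-p_a\cdot\kappa(w)\]
for some integer $\kappa(w)$. For every $i$, we have
\[\sum_{j\ne i}u_j=p_a\kappa(w)+c_a(w)-u_i,\qquad\text{where}\qquad -p_a<c_a(w)-u_i\le 0.\]
Hence $\kappa(w)=\lceil \sum_{j\ne i}u_j/p_a\rceil$, and this expression does not involve $w_i$. As this holds for every $i$, the function $\kappa$ is $\emptyset$-local on $B_t$.
\end{proof}

\section{Shortening a star system}
\label{sect-shortening}

In this section we prove Proposition \ref{prop-shortening}. Both cases rely on the following version of Behrend's argument, in which the carries are read off from a building block.

\begin{lemma}\label{lemma-squares}
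Let $k\in\{4,5\}$, and let $R\su X$ be the solution set of a star system of length $\ell$. Let $b$ be a positive integer and $t=4K\lceil\ell/b\rceil$. Then there is a function $\Phi$ of degree at most $3$ on $X\times B_t$ with $0\le\Phi\le 256t\cdot4^b$, such that
\[\{(x,w)\in X\times B_t\mid\Phi(x,w)=0\}\su X\times U_t\]
is a $(1/2)$-lift of $R$.
\end{lemma}
\begin{proof}
Let $M=2^b$ and $d=\lceil\ell/b\rceil$. By adding trivial congruences, we may assume that the system consists of exactly $K$ congruences. Split the word $c(w)$ of a point $w\in B_t$ into $Kd$ groups of four entries, and read a group $(\beta_0,\beta_1,\beta_2,\beta_3)$ as the integer $\beta_0+2\beta_1+4\beta_2-8\beta_3$. This identifies $\{0,1\}^t$ with $\{-8,\dots,7\}^{Kd}$. By Lemma \ref{lemma-key}, each of the resulting $Kd$ integers is a function of degree at most $1$ on $B_t$. We assign $d$ of these integers to each congruence.

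Consider one congruence (\ref{eq-star}), with centre $h$ and modulus $m<M^d$. Denote the integers assigned to it by $q,z_1,\dots,z_{d-1}$, and put $z_0=z_d=0$. We may assume that each $g_j$ takes values in $\{0,\dots,m-1\}$. Write $g_j=\sum_{a=0}^{d-1}g_{j,a}M^a$ and $m=\sum_{a=0}^{d-1}m_aM^a$ with digits in $\{0,\dots,M-1\}$, and define
\[E_a(x,w)=\sum_{j=1}^kg_{j,a}(x_h,x_j)-qm_a+z_a-Mz_{a+1}\qquad\text{for }a=0,\dots,d-1.\]
By telescoping, we have
\begin{equation}\label{eq-telescope}
\sum_{a=0}^{d-1}E_aM^a=\sum_{j=1}^kg_j(x_h,x_j)-qm.
\end{equation}
So if $E_0=\dots=E_{d-1}=0$, then $x$ satisfies the congruence.

Conversely, suppose that $x$ satisfies the congruence. We claim that there is exactly one choice of $q,z_1,\dots,z_{d-1}\in\{-8,\dots,7\}$ with $E_0=\dots=E_{d-1}=0$. By (\ref{eq-telescope}) we have to take $q=\sum_jg_j/m$, which is an integer in $\{0,\dots,k-1\}$. The numbers $D_a=\sum_jg_{j,a}-qm_a$ then satisfy $|D_a|\le k(M-1)$ and $\sum_aD_aM^a=0$. Now the equations $E_a=0$ are equivalent to
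\[z_a=M^{-a}\sum_{a'<a}D_{a'}M^{a'}\qquad\text{for }a=1,\dots,d-1.\]
The right-hand side equals $-\sum_{a'\ge a}D_{a'}M^{a'-a}$, so it is an integer, and its absolute value is less than $k\le5$. This proves the claim.

Let $\Phi$ be the sum of the squares $E_a^2$, taken over all $a$ and all $K$ congruences. If $x\notin R$, then $\Phi(x,w)>0$ for all $w\in B_t$. If $x\in R$, then by the claim there is a word $\gamma\in\{0,1\}^t$ such that $\Phi(x,w)=0$ if and only if $c(w)=\gamma$. By Fact \ref{fact-words}, the zero set of $\Phi$ is therefore a $(1/2)$-lift of $R$. Furthermore, we always have $|E_a|\le 5M+8M+8+8M\le 32M$, and so $\Phi\le Kd\cdot(32M)^2=256t\cdot4^b$.

Finally, as $q$ and the $z_a$ have degree at most $1$, each $E_a$ is a sum of functions that are $\{h,j\}$-local on $X\times B_t$ for some $j$. Here the centre $h$ is the same for all summands. Hence $E_a^2$ is a sum of functions that are $\{h,j,j'\}$-local for some $j$ and $j'$, and so $\Phi$ has degree at most $3$.
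\end{proof}

For $k=4$, we test the condition $\Phi=0$ directly.

\begin{proof}[Proof of Proposition \ref{prop-shortening} for $k=4$]
Apply Lemma \ref{lemma-squares} with $b=\lceil 400K\log_2\ell\rceil$. If $\ell$ is sufficiently large, we have $t\le\ell/(50\log_2\ell)$ and $1001t\le\ell$, so (\ref{eq-size-P}) gives $\log_2P_t\le\ell/25$. Let $W=U_t$, which has side $P_t^5\le2^{\ell/4}$. Let $R'=X\times A_t$, and let $R^*\su X\times B_t$ be the zero set of $\Phi$.

Condition (i) holds by Lemma \ref{lemma-squares}. Condition (ii) holds because $R'$ is defined by the five star congruences (\ref{eq-block}), whose modulus is $P_t<2^{\lfloor\ell/2\rfloor}$. For (iii), recall that $X\times B_t$ has a test inside $R'$ of cost $4$. Since $\Phi$ has degree at most $3=k-1$ on $X\times B_t$, we can apply Fact \ref{fact-gap} with $\lambda=1$ and $L=256t\cdot4^b$. This gives a test for $R^*$ inside $X\times B_t$ of cost $O(b+\log t)=O(\log\ell)$, and (iii) follows from Fact \ref{fact-compose}(iii).
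\end{proof}

For $k=5$, we have one degree to spare. We use it to replace $\Phi$ by a function whose non-zero values all have the same order of magnitude, so that the test in Fact \ref{fact-gap} has bounded cost. This allows us to take much longer digits. We need the following standard fact, where $\Vert\cdot\Vert$ denotes the distance to the nearest integer.

\begin{fact}\label{fact-frequencies}
Let $\mu$ be a positive integer, $m=2^\mu$ and $T=8\mu$. Then there are integers $\xi_1,\dots,\xi_T$ such that for every non-zero $\sigma\in\Z_m$, we have $\Vert\xi_a\sigma/m\Vert\ge1/4$ for at least $T/4$ indices $a$.
\end{fact}
\begin{proof}
Choose $\xi_1,\dots,\xi_T\in\{0,\dots,m-1\}$ independently and uniformly at random. For $\sigma\ne0$, the point $\xi_a\sigma/m$ is uniformly distributed on a subgroup of $\mathbb{R}/\Z$ of order $2^j$ for some $j\ge1$. So $\Vert\xi_a\sigma/m\Vert\ge1/4$ holds with probability at least $1/2$. By Hoeffding's inequality, the conclusion fails for a given $\sigma$ with probability at most $\exp(-T/8)<1/m$, and a union bound finishes the proof.
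\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-shortening} for $k=5$]
Apply Lemma \ref{lemma-squares} with $b=\lceil\sqrt\ell\rceil$, so that $t=O(\sqrt\ell)$. Let $m=2^\mu$ be the smallest power of two larger than $256t\cdot4^b$, and take $T=8\mu=O(\sqrt\ell)$ and $\xi_1,\dots,\xi_T$ as in Fact \ref{fact-frequencies}. In this proof, $S$ always ranges over the ten $3$-element subsets of $\{1,\dots,5\}$. We can write $\Phi=\sum_SF_S$, where $F_S$ is $S$-local on $X\times B_t$.

Let $p_1,\dots,p_T$ now denote the prime factors of $P_T$. For $y\in\Z_m$ and $a=1,\dots,T$, let
\[\varphi_a(y)=\lfloor 64\cdot\{\xi_ay/m\}\rfloor\in\{0,\dots,63\},\]
where $\{\cdot\}$ denotes the fractional part. Let $\varphi(y)\in\Z_{P_T}$ be the residue with $\varphi(y)\equiv\varphi_a(y)\pmod{p_a}$ for all $a$. Finally, let $J=\{0,\dots,315\}$, noting that $315=5\cdot63$.

\textit{The shorter system.} Let $Y$ be the box all of whose factors are $\Z_m^{10}$, and let $W$ be the product of $U_t$, of $Y$, and of $3160$ copies of $U_T$. We write the points of $W$ as $(w,y,v)$. Here $w\in U_t$, the $i$-th coordinate of $y\in Y$ consists of residues $y_{i,S}\in\Z_m$ for all $S$, and $v$ consists of points $v^{S,j}\in U_T$ for all $S$ and all $j\in J$. Let $R'\su X\times W$ be defined by the conditions $w\in A_t$ and $v^{S,j}\in A_T$ for all $S$ and $j$, together with
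\begin{equation}\label{eq-total}
\sum_S\sum_{i=1}^5y_{i,S}\equiv0\pmod m
\end{equation}
and, for every $S$,
\begin{equation}\label{eq-link}
\sum_{j\in J}s_0(v^{S,j})\equiv1\pmod{P_T}\qquad\text{and}\qquad\sum_{j\in J}j\cdot s_0(v^{S,j})\equiv\sum_{i=1}^5\varphi(y_{i,S})\pmod{P_T}.
\end{equation}
In (\ref{eq-total}) and (\ref{eq-link}), both sides are sums of functions of single coordinates. So $R'$ is defined by $6\cdot3161+21\le K$ star congruences. By (\ref{eq-size-P}), the logarithms of the moduli $P_t$, $m$ and $P_T$, and also the logarithm of the side of $W$, are $O(\sqrt\ell\log\ell)$. For large $\ell$, this shows (ii) as well as the required bound on the side of $W$.

Let $\Omega$ be the set of all points of $R'$ with $w\in B_t$ and $v^{S,j}\in B_T$ for all $S$ and $j$. Then $\Omega$ has a test inside $R'$ of cost at most $5\cdot3161$. Define
\[H_{S,a}(y)=\sum_{i=1}^5\varphi_a(y_{i,S})\in J.\]
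Reducing (\ref{eq-link}) modulo each of the primes $p_a>1000$, we see that for points $v^{S,j}\in A_T$ the congruences (\ref{eq-link}) are equivalent to
\begin{equation}\label{eq-words}
c_a(v^{S,j})=\begin{cases}1&\text{if }j=H_{S,a}(y),\\0&\text{otherwise}\end{cases}\qquad\text{for all }j\in J\text{ and }a=1,\dots,T.
\end{equation}
Indeed, the first congruence says that for each $a$ there is exactly one $j$ with $c_a(v^{S,j})=1$, and the second one says that this $j$ equals $H_{S,a}(y)$.

\textit{The lift.} Let $R^*$ be the set of all points of $\Omega$ at which the residues
\[\sigma_S=F_S(x,w)-\sum_{i=1}^5y_{i,S}\in\Z_m\]
vanish for all $S$. If all $\sigma_S$ vanish, then (\ref{eq-total}) is equivalent to $\Phi(x,w)\equiv0\pmod m$. Since $0\le\Phi<m$, this is in turn equivalent to $\Phi(x,w)=0$. Hence $R^*$ consists precisely of the points $(x,w,y,v)$ satisfying the following three conditions:
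\begin{itemize}
\item $w\in B_t$ and $\Phi(x,w)=0$;
\item $\sum_{i}y_{i,S}\equiv F_S(x,w)\pmod m$ for all $S$;
\item each $v^{S,j}$ lies in $B_T$ and has the word prescribed by (\ref{eq-words}).
\end{itemize}
By Lemma \ref{lemma-squares}, the first condition defines a $(1/2)$-lift of $R$. For fixed $(x,w)$, the second condition defines a separated subset of $Y$ of density $1$. For fixed $y$, by Fact \ref{fact-words} the third condition restricts each $v^{S,j}$ to a separated set of density at least $1/2$. So by Fact \ref{fact-compose}(ii), the set $R^*$ is a $2^{-3161}$-lift of $R$, which shows (i).

\textit{The test.} For an integer $F$, let $\chi_{a,j}(F)=1$ if $\Vert\xi_aF/m-j/64\Vert>1/8$, and let $\chi_{a,j}(F)=0$ otherwise. Consider the function
\[\Psi(x,w,y,v)=\sum_S\sum_{a=1}^T\sum_{j\in J}\chi_{a,j}\big(F_S(x,w)\big)\cdot c_a(v^{S,j})\]
on $\Omega$. In each summand the first factor is $S$-local, and by Lemma \ref{lemma-key} the second factor has degree at most $1$. So $\Psi$ has degree at most $4=k-1$ on $\Omega$.

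By (\ref{eq-words}), the value of $\Psi$ is the number of pairs $(S,a)$ with $\Vert\xi_aF_S/m-H_{S,a}/64\Vert>1/8$. In particular, $\Psi\le10T$. By the definition of $\varphi_a$, we have
\[\frac{\xi_aF_S}{m}-\frac{H_{S,a}}{64}\equiv\frac{\xi_a\sigma_S}{m}+\theta_{S,a}\pmod 1\qquad\text{for some}\quad 0\le\theta_{S,a}<\frac5{64}.\]
If all $\sigma_S$ vanish, then $\Psi=0$, because $5/64<1/8$. If $\sigma_S\ne0$ for some $S$, then $\Vert\xi_a\sigma_S/m\Vert\ge1/4$ for at least $T/4$ indices $a$. As $1/4-5/64>1/8$, we then have $\Psi\ge T/4$. Thus, $R^*$ is the zero set of $\Psi$, and all other values of $\Psi$ lie in $[T/4,10T]$. By Fact \ref{fact-gap} with $\lambda=T/4$ and $L=40$, the set $R^*$ has a test inside $\Omega$ of cost at most $5\log_2400$. Combining it with the test for $\Omega$ inside $R'$ gives (iii), provided that $C_0$ is a sufficiently large absolute constant.
\end{proof}

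\section{Concluding remarks}
\label{sect-concluding}

The most interesting remaining question is whether Behrend-type constructions give the right order of magnitude for $f_3(n)$, that is, in the original problem of Ruzsa and Szemer\'edi. The building blocks in Section \ref{sect-blocks} also exist for $k=3$. However, the congruences (\ref{eq-block}) defining them have degree $2$, and the sum of squares in Lemma \ref{lemma-squares} then has degree $3$, whereas for $k=3$ Fact \ref{fact-gap} requires degree at most $2$. So the tetrahedron is the smallest simplex to which our method applies.

Let us also explain why we do not obtain new corner-free or progression-free sets. A corner-free set corresponds to a hypergraph whose simplices all lie in the hyperplane $x_1+\dots+x_k=0$. Our simplices lie in a lift of this hyperplane, in which the sums of the additional entries are non-linear functions of the earlier entries (such as the carries, or the products in (\ref{eq-block})). This freedom is not available in the arithmetic problems, and in view of \cite{leng-sah-sawhney,openai} there can be no progression-free sets with the densities in Theorems \ref{thm-four} and \ref{thm-five}.

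Finally, our lower bounds are still far from the upper bounds given by the regularity method. For $k=4$, one factor of $\log\ell$ in (\ref{eq-Gamma}) is the number of steps of the recursion, and the other one comes from the size of the primes in the building block. It would be interesting to decide whether $f_4(n)\ge n^3/(\log n)^{O(1)}$. For $k\ge5$ each step only has bounded cost, so a bound of a different shape would require a way to shorten a star system by more than a power in a single step.

MSC classification:\\
05C65 Hypergraphs\\
05D05 Extremal set theory\\
11B25 Arithmetic progressions

\end{document}
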